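\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\a{\alpha}
\def\ep{\varepsilon}
\def\I{{\bf 1}}
\def\HH{{\mathcal H}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Sample Path Properties of Hermite Processes:\\
Small Balls, Chung's Law and Local Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z=\{Z(t),\,t\in\R_+\}$ be the Hermite process of order $q\ge2$
and index $H\in(1/2,1)$. We show that this non-Gaussian process has a
form of strong local nondeterminism, and we prove a decoupling
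inequality for its paths. We deduce that
$\ep^{1/H}\log\P\{\max_{[0,1]}|Z|\le\ep\}$ has a finite negative
limit. This gives Chung's law of the iterated logarithm and the exact
modulus of non-differentiability of $Z$.

We also prove that the local times of $Z$ are jointly continuous. We
find the logarithmic asymptotics of their tails, their exact local and
uniform moduli of continuity in time, and the exact Hausdorff measure
functions of the graph and the level sets. In all these results the
order $q$ affects only the constants.
\end{abstract}

{\sc Running head:} Sample Path Properties of Hermite Processes

\medskip
{\sc 2020 AMS Classification Numbers:} Primary 60G17, 60G18;
secondary 60F10, 60J55.

\section{Introduction}

Much of what is known about the fine structure of Gaussian sample
paths rests on local nondeterminism, a notion due to Berman (1973).
For fractional Brownian motion (fBm), its strong form leads to small
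ball estimates and Chung's law of the iterated logarithm [Monrad and
Rootz\'en (1995)], to exact Hausdorff measure functions [Talagrand
(1995)], and to sharp H\"older conditions for local times [Xiao
(1997)]. For fBm one even knows that exact constants exist: see Li and
Linde (1998) for small balls, Chen et al.\ (2011) for the tail of the
local time, and Wang and Xiao (2019) for the modulus of
non-differentiability. Tudor and Xiao (2007) looked for a method that
applies to other self-similar Gaussian processes. They combined strong
local nondeterminism with a stochastic integral representation, and
obtained Chung's law, H\"older conditions and tail estimates for
bifractional Brownian motion. This whole theory depends on Gaussian
conditional variances and on inequalities for convex symmetric sets.

The purpose of this paper is to build the corresponding theory, with
exact constants, for the Hermite processes. These are the non-Gaussian
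limits of partial sums of functions of long-range dependent Gaussian
sequences [Dobrushin and Major (1979), Taqqu (1979); see also Tudor
(2013)]. Fix an integer $q\ge2$ and $H\in(1/2,1)$, and put
\[
\a=\frac{2(1-H)}q\in\Big(0,\frac1q\Big).
\]
The Hermite process of order $q$ and index $H$ is the continuous
version of the multiple Wiener-It\^o integral
\begin{equation}\label{Eq:def}
Z(t)=c_{1,1}\int_{\R^q}\Big(\int_0^t\prod_{j=1}^q
(s-x_j)_+^{-(1+\a)/2}\,ds\Big)\,dB(x_1)\cdots dB(x_q),
\end{equation}
where $B$ is a two-sided Brownian motion. It is $H$-self-similar and
has stationary increments. For $q=2$ it is the Rosenblatt process, and
$q=1$ would give fBm.

The large values of $Z$ are well understood: Mori and Oodaira (1986)
proved a law of the iterated logarithm with normalization
$t^H(\log\log t)^{q/2}$. Less is known about small values. Ayache
(2020) obtained a nearly optimal lower bound for the local
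oscillations, which shows that the paths are nowhere differentiable.
For $q=2$, where spectral theory is available, Kerchev et al.\ (2021)
proved joint continuity of the local times, together with H\"older
conditions in which the logarithmic factors have the power $2H$.
Loosveldt, Nachit and Nourdin (2025) showed that the
finite-dimensional densities are smooth when $q=2$, and Loosveldt,
Nachit, Nourdin and Tudor (2025) showed that they exist for every $q$.
To our knowledge, the order of the small ball probability and Chung's
law have not been established for any $q\ge2$, nor has joint
continuity of the local times for $q\ge3$.

We prove that $Z$ always has a jointly continuous local time $L(x,t)$,
and that there are constants $\kappa,\theta\in(0,\infty)$ such that
\begin{equation}\label{Eq:main}
\begin{split}
\lim_{\ep\to0}\ep^{1/H}\log\P\Big\{\max_{0\le t\le1}|Z(t)|\le\ep\Big\}&=-\kappa,\\
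\lim_{y\to\infty}y^{-1/H}\log\P\Big\{\max_{x\in\R}L(x,1)>y\Big\}&=-\theta.
\end{split}
\end{equation}
The constant in Chung's law and in the modulus of
non-differentiability is $\kappa^H$. The constant in the local and
uniform moduli of the local time is $\theta^{-H}$, and the correct
power of the logarithmic factors there is $H$. So, unlike the large
values, the small values of $Z$ obey laws of the same form as those of
fBm.

There are two main tools. First, after a suitable conditioning, the
increments of $Z$ over non-overlapping intervals become polynomials in
independent normal variables with deterministic leading coefficients.
This replaces the Gaussian conditional variance. Second, on events that
keep the path near one level, the low frequencies of the underlying
noise cannot be large. Such events can therefore be decoupled in spite
of the long-range dependence, and (\ref{Eq:main}) follows by
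subadditivity.

Several devices are borrowed. Subadditivity is the method of Li and
Linde (1998) and Chen et al.\ (2011) in the Gaussian case. Splitting
off independent local pieces of a Gaussian field is familiar in
percolation theory [see Duminil-Copin et al.\ (2023)], and our finite
range decomposition is of the type in Hainzl and Seiringer (2002). The
use of disjoint bands of scales in the Borel-Cantelli arguments follows
Monrad and Rootz\'en (1995) and Tudor and Xiao (2007).

Section 2 proves strong local nondeterminism. Section 3 gives an
integral representation and the decoupling inequality. Small ball
probabilities and Chung's law are treated in Section 4, and local times
and Hausdorff measures in Section 5.

The letter $c$ stands for a positive finite constant that may change
from line to line, and constants that we refer to later are written
$c_{i,j}$. The norm of $L^p(\P)$ is $\|\cdot\|_p$. For $I=[s,t]$ we
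write $Z(I)=Z(t)-Z(s)$ and $\omega(I)=\max_IZ-\min_IZ$.

\section{Strong local nondeterminism}

Our form of strong local nondeterminism is an estimate for
characteristic functions. It matters that its constant does not depend
on the number of intervals.

\begin{proposition}\label{Prop:SLND}
There is a constant $c_{2,1}>0$ with the following property. Let
$I_1,\dots,I_n$ be non-overlapping compact intervals, and let
$\mathcal G$ be generated by the increments of $Z$ over intervals that
overlap none of them. Then for all $v\in\R^n$, almost surely,
\begin{equation}\label{Eq:SLND}
\Big|\E\Big(e^{i\sum_{j}v_jZ(I_j)}\,\Big|\,\mathcal G\Big)\Big|
\le\exp\Big(n-c_{2,1}\sum_{j=1}^n|v_j|^{1/H}|I_j|\Big).
\end{equation}
\end{proposition}

We first recall some facts on Wick powers [see Janson (1997)]. Let $Y$
be a centered Gaussian generalized process on $\R$ whose covariance
kernel satisfies $|C(s,t)|\le c(1+|s-t|^{-\a})$. Since $\a q<1$, the
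kernel is locally in $L^q$. Hence, for $k\le q$ and bounded $f$ of
compact support, $\int f\,\wick{Y^k}$ is defined as the $L^2$-limit of
the same expression for mollifications of $Y$. It lies in the $k$-th
chaos, and its second moment is $k!\iint f(s)f(t)C(s,t)^k\,ds\,dt$. If
$V$ is an ordinary centered Gaussian process of bounded variance that
is independent of $Y$, then
\begin{equation}\label{Eq:binom}
\wick{(Y+V)^q}=\sum_{k=0}^q\binom qk\,\wick{V^{q-k}}\;\wick{Y^k}.
\end{equation}

Let $\phi$ have covariance $|s-t|^{-\a}$, and so spectral density
$c|\lambda|^{\a-1}$. For a suitable $c_{1,1}$, which we now fix,
(\ref{Eq:def}) says that
\begin{equation}\label{Eq:wick}
Z(t)=\int_0^t\wick{\phi^q}(s)\,ds.
\end{equation}
Another choice of $c_{1,1}$ would only rescale $\kappa$ and $\theta$.
Hypercontractivity gives $\|Z(I)\|_p\le c\,p^{q/2}|I|^H$. By chaining,
$Z$ is locally H\"older continuous of every order less than $H$, and
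\begin{equation}\label{Eq:Xi}
\P\{\Xi>y\}\le c\,e^{-y^{2/q}/c},\qquad\hbox{where }\
\Xi=\sup_{I\subset[0,1]}\frac{|Z(I)|}{|I|^{1/2}}.
\end{equation}

\begin{lemma}\label{Lem:split}
There is a constant $c_{2,2}>0$ such that, for any non-overlapping
compact intervals $J_1,\dots,J_l$ and
$\psi_j=c_{2,2}|J_j|^{-\a/2}\I_{J_j}$, the process $\phi$ has the law
of $Y+\sum_j\xi_j\psi_j$. Here the $\xi_j$ are independent standard
normal variables, and $Y$ is a centered Gaussian generalized process
independent of them.
\end{lemma}

\begin{proof}
Put
\[
[\psi]^2=\iint\frac{|\psi(s)-\psi(t)|^2}{|s-t|^{2-\a}}\,ds\,dt
=c\int|\widehat\psi(\lambda)|^2|\lambda|^{1-\a}\,d\lambda.
\]
For a test function $g$, the Cauchy-Schwarz inequality gives
$(\int g\psi)^2\le c\,[\psi]^2\,{\rm Var}\,\phi(g)$. We have
$[\I_J]^2=c|J|^\a$. For almost every $(s,t)$, at most two of the
differences $\psi_j(s)-\psi_j(t)$ are nonzero. Therefore
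\[
\Big[\sum_ja_j\psi_j\Big]^2\le2\sum_ja_j^2[\psi_j]^2
=c\,c_{2,2}^2\sum_ja_j^2.
\]
Taking $a_j=\int g\psi_j$ and $c_{2,2}$ small, we get
$\sum_j(\int g\psi_j)^2\le{\rm Var}\,\phi(g)$. Thus
$|s-t|^{-\a}-\sum_j\psi_j(s)\psi_j(t)$ is a covariance kernel, and we
let $Y$ have this covariance.
\end{proof}

\begin{lemma}\label{Lem:vdC}
Let $P(x)=\sum_{k=0}^qa_kx^k$ be a real polynomial with $a_q\ne0$, and
let $\xi$ be standard normal. Then $|\E e^{iP(\xi)}|\le c|a_q|^{-1/q}$,
where $c$ depends only on $q$.
\end{lemma}

\begin{proof}
Since $P^{(q)}=q!\,a_q$, van der Corput's lemma [Stein (1993), Chapter
VIII] gives $|\int_0^xe^{iP(y)}dy|\le c|a_q|^{-1/q}$ for all $x$. Now
integrate by parts against the normal density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:SLND}]
Let $A$ be a large constant. Divide $I_j$ into
$k_j=\lfloor(|v_j|/A)^{1/H}|I_j|\rfloor$ equal pieces, leaving it out
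if $k_j=0$. Apply Lemma \ref{Lem:split} to the family of all pieces.
If $J$ is a piece and $\xi$ is its normal variable, (\ref{Eq:binom})
gives
\[
Z(J)=\sum_{k=0}^q\binom qk\big(c_{2,2}|J|^{-\a/2}\big)^{q-k}\,
\wick{\xi^{q-k}}\int_J\wick{Y^k}.
\]
Given $Y$, this is a polynomial in $\xi$ alone, with leading
coefficient $c_{2,2}^q|J|^{1-q\a/2}=c_{2,2}^q|J|^H$. The increments
over intervals that overlap no piece are functions of $Y$. In
particular, $\mathcal G\subset\sigma(Y)$.

It follows that, given $Y$, the modulus of the characteristic function
is a product over the pieces. A piece $J$ of $I_j$ satisfies
$|v_j||J|^H\ge A$. By Lemma \ref{Lem:vdC}, its factor is at most
$e^{-1}$ if $A$ is large enough. The product is then at most
$\exp(-\sum_jk_j)$, which proves (\ref{Eq:SLND}) with
$c_{2,1}=A^{-1/H}$.
\end{proof}

Since $1/H>1$, Fourier inversion yields the following.

\begin{corollary}\label{Cor:density}
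The vector $(Z(I_1),\dots,Z(I_n))$ has a density that extends to an
entire function. This density, and the conditional density given
$\mathcal G$, are bounded by $c_{2,3}^n\prod_j|I_j|^{-H}$, where
$c_{2,3}$ depends only on $q$ and $H$.
\end{corollary}

\section{An integral representation and decoupling}

Fix a smooth even function $u\ge0$ supported in $[-1/2,1/2]$, and put
$w=u*u$. We normalize $u$ so that
$\int_0^\infty w(1/r)r^{-1-\a}dr=1$. Let $W$ be a white noise on
$\R\times(0,\infty)$. For $0\le a<b\le\infty$, define
\begin{equation}\label{Eq:rep}
\phi_{a,b}(s)=\int_{\R\times(a,b)}u\Big(\frac{s-y}r\Big)\,
r^{-1-\a/2}\,W(dy,dr),
\end{equation}
as a generalized process if $a=0$. It is stationary, with covariance
$C_{a,b}(x)=\int_a^bw(x/r)r^{-1-\a}dr\ge0$. Since
$C_{0,\infty}(x)=|x|^{-\a}$, we take $\phi=\phi_{0,\infty}$ in
(\ref{Eq:wick}) from now on.

Put $Z_{a,b}(t)=\int_0^t\wick{\phi_{a,b}^q}$. The increments of
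$Z_{a,b}$ in $[s,t]$ depend only on the restriction of $W$ to
$[s-b/2,t+b/2]\times(a,b)$. Thus disjoint bands $(a,b)$ give
independent processes, and so do time intervals at distance at least
$b$ from one another.

\begin{lemma}\label{Lem:band}
Let $\nu=\frac12\min\{H-\frac12,\a\}$. If $N\ge1$, $a\le r/N$ and
$b\ge Nr$, then for all $t\ge0$ and $p\ge1$,
\[
\Big\|\max_{0\le s\le r}\big|(Z-Z_{a,b})([t,t+s])\big|\Big\|_p
\le c_p\,N^{-\nu}r^H.
\]
\end{lemma}

\begin{proof}
By scaling and stationarity, we may take $t=0$ and $r=1$. We have
$0\le|x|^{-\a}-C_{a,b}(x)\le|x|^{-\a}\I_{\{|x|\le a\}}+c\,b^{-\a}$.
Also, $Z_{a,b}$ is the conditional expectation of $Z$ given
$\phi_{a,b}$. Since $1-\a q=2H-1$, for $I\subset[0,1]$ we obtain
\[
\begin{split}
\E\big[(Z-Z_{a,b})(I)^2\big]
&=q!\iint_{I^2}\big(|x-y|^{-\a q}-C_{a,b}(x-y)^q\big)\,dx\,dy\\
&\le c|I|\min\{a,|I|\}^{2H-1}+c\,b^{-\a}|I|^{2H}
\le c\,N^{-2\nu}|I|^{H+1/2}.
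\end{split}
\]
Hypercontractivity and chaining complete the proof.
\end{proof}

Lemma \ref{Lem:band} gives independence only across gaps that are much
longer than the intervals. To prove (\ref{Eq:main}), we need gaps that
are much shorter. For $\delta\in(0,1)$ and $T\ge1$, let $D(\delta,T)$
be the set of $z\in C[0,1]$ with the following property: there is a
level $x$ such that every closed subinterval of length $\delta$
contains a point $t$ with $|z(t)-x|\le\delta T^{q/2}$. This set is
closed and increases with $\delta$. For $B=[s,s+1]$, let $Z^B$ be the
path $Z(s+\cdot)-Z(s)$ in $C[0,1]$. We write $Z$ for $Z^{[0,1]}$.

\begin{proposition}\label{Prop:dec}
Let $R,\tau,K>0$. There exist $\delta>0$ and $T_0$ such that
\begin{equation}\label{Eq:dec}
\E\prod_{j=1}^n\big(G_j\I_{D(\delta,T)}\big)(Z^{B_j})
\le\prod_{j=1}^ne^{\tau T}\big(\E G_j(Z)+e^{-KT}\big)
\end{equation}
for all $T\ge T_0$, all $n\ge1$, all unit intervals $B_1,\dots,B_n$ at
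mutual distances at least $R$, and all Borel functions
$G_j:C[0,1]\to[0,1]$.
\end{proposition}

We prepare the proof with some notation and two lemmas. Fix $R$, and
write $\phi=\phi_R+m_R$, where $\phi_R=\phi_{0,R}$ and
$m_R=\phi_{R,\infty}$. Their spectral densities are constant multiples
of
\begin{equation}\label{Eq:spec}
|\lambda|^{\a-1}\int_0^{R|\lambda|}\widehat w(s)s^{-\a}ds
\qquad\hbox{and}\qquad
|\lambda|^{\a-1}\int_{R|\lambda|}^\infty\widehat w(s)s^{-\a}ds.
\end{equation}
Here $\widehat w\ge0$ is rapidly decreasing and $\widehat w(0)>0$. So
$m_R$ has smooth paths, and $m_R'$ has a bounded spectral density. The
covariance operator of $m_R'$ on $L^2(U)$ therefore has norm at most
$c$ and trace $c|U|$. Hence there is $c_{3,1}>0$, depending on $R$,
such that for all bounded Borel sets $U$,
\begin{equation}\label{Eq:expm}
\E\exp\Big(c_{3,1}\int_Um_R'(s)^2ds\Big)\le e^{c|U|}.
\end{equation}

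Put $X_k(t)=\int_0^t\wick{\phi_R^k}$. Let ${\bf H}_j$ be the monic
Hermite polynomial of degree $j$ for the variance $\E m_R(0)^2$. For a
deterministic continuous function $m$, we denote by $\P_m$ the law of
the pair
\begin{equation}\label{Eq:Pm}
\phi=m+\phi_R,\qquad
Z(t)=\sum_{k=0}^q\binom qk\int_0^t{\bf H}_{q-k}(m)\,\wick{\phi_R^k}.
\end{equation}
By (\ref{Eq:binom}), this is the conditional law given $m_R=m$. If $m$
is absolutely continuous, the integrals in (\ref{Eq:Pm}) are
Riemann-Stieltjes integrals with respect to the $X_k$.

The first density in (\ref{Eq:spec}) is comparable to
$(1+|\lambda|)^{\a-1}$. So the Cameron-Martin space $\HH$ of $\phi_R$
on $[0,1]$ is the Sobolev space $W^{(1-\a)/2,2}[0,1]$, with an
equivalent norm. Since $q<2/\a$, both embeddings
\begin{equation}\label{Eq:emb}
W^{1,2}[0,1]\subset\HH\subset L^q[0,1]
\end{equation}
are compact. The functions $\Gamma g=C_{0,R}*g$, where $g$ is a step
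function on $[0,1]$, are absolutely continuous and dense in $\HH$.

By the binomial formula for Hermite polynomials, translating $\phi_R$
in (\ref{Eq:Pm}) has the same effect as translating $m$. The
Cameron-Martin formula and H\"older's inequality thus give, for
$\eta\in(0,1)$ and Borel sets $A\subset C[0,1]$,
\begin{equation}\label{Eq:CM}
\P_m\{Z\in A\}\le\P_{\widetilde m}\{Z\in A\}^{1-\eta}
\exp\Big(\frac{\|m-\widetilde m\|_\HH^2}{2\eta}\Big).
\end{equation}

The first lemma is the large deviation upper bound for Banach space
valued Wiener chaos, applied to $(X_1,\dots,X_q)$ in $C[0,1]^q$. See
Ledoux (1990), and Hairer and Weber (2015, Section 3) for components of
different orders. The limit points are the means of $X_k$ after
translation of $\phi_R$ by $h$, which equal $\int_0^th^k$.

\begin{lemma}\label{Lem:LDP}
Let $K,\rho>0$ and $\mathcal B=\{h\in\HH:\|h\|_\HH^2\le2K+1\}$. For all
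large $T$, with probability at least $1-e^{-KT}$ there is
$h\in\mathcal B$ such that
\[
\max_{1\le k\le q}\ \max_{0\le t\le1}
\Big|T^{-k/2}X_k(t)-\int_0^th(s)^k\,ds\Big|\le\rho.
\]
\end{lemma}

\begin{lemma}\label{Lem:low}
Let $K>0$, and let $\mu$ denote an absolutely continuous function on
$[0,1]$.
\begin{itemize}
\item[(i)] For every $M$ there is $M'$ such that, for all large $T$,
\[
\P_{\sqrt T\mu}\{Z\in D(1/4,T)\}\le e^{-KT}
\]
whenever $\int_0^1|\mu'|\le M$ and $|\mu(0)|\ge M'$.
\item[(ii)] Given $\mu$, a step function $g$ on $[0,1]$ and $\eta>0$,
there is $\delta>0$ such that, for all large $T$,
\[
\P_{\sqrt T\mu}\big\{Z\in D(\delta,T),\ |\phi(g)|>\eta\sqrt T\big\}
\le e^{-KT}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We show that each event is disjoint from the event of Lemma
\ref{Lem:LDP} when $\rho$ is small. On the latter event, integration by
parts in (\ref{Eq:Pm}) shows that $z=T^{-q/2}Z$ satisfies
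\begin{equation}\label{Eq:skeleton}
\max_{0\le t\le1}\Big|z(t)-\int_0^t(\mu+h)^q\Big|
\le c\,(\rho+T^{-1})\Big(1+|\mu(0)|+\int_0^1|\mu'|\Big)^q,
\end{equation}
where $c$ does not depend on $\mu$, $\rho$ or $T$.

(i) By (\ref{Eq:emb}), the functions $\mu+h-\mu(0)$ are bounded in
$L^q$. So if $M'$ is large, then
$|\int_s^t(\mu+h)^q|\ge|\mu(0)|^q/3$ whenever $t-s\ge1/2$. For small
$\rho$ and large $T$, (\ref{Eq:skeleton}) then gives
$|z(t)-z(s)|\ge|\mu(0)|^q/4>1/2$ for all $s\le1/4$ and $t\ge3/4$. Hence
$Z\notin D(1/4,T)$.

(ii) Take $\rho=\delta$ and $T\ge1/\delta$. In addition to
(\ref{Eq:skeleton}), we have
$|T^{-1/2}\phi(g)-\int g(\mu+h)|\le c\delta$. Suppose that the two
events meet for a sequence $\delta_n\to0$, with corresponding $h_n$ and
$z_n\in D(\delta_n,1)$. By (\ref{Eq:emb}), we may assume that
$\mu+h_n\to v$ in $L^q$. Then $|\int gv|\ge\eta$, and $z_n(t)$
converges uniformly to $\int_0^tv^q$. A uniform limit of elements of
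$D(\delta_n,1)$ is constant. Hence $v=0$ almost everywhere, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:dec}]
We claim that there is $\delta\le1/4$ such that, for all large $T$, all
$m\in C^1[0,1]$ and all Borel sets $A\subset D(\delta,T)$,
\begin{equation}\label{Eq:point}
\P_m\{Z\in A\}\le\pi\exp\Big(\frac{\tau T}2+c_{3,1}\int_0^1m'^2\Big),
\qquad\hbox{where }\ \pi=\P\{Z\in A\}+e^{-KT}.
\end{equation}
Write $m=\sqrt T\mu$. If $\int\mu'^2\ge K/c_{3,1}$, the right-hand side
is at least 1. If $\int\mu'^2<K/c_{3,1}$ and $|\mu(0)|\ge M'$, the
claim follows from Lemma \ref{Lem:low}(i).

The remaining functions $\mu$ form a relatively compact subset of
$\HH$. Fix a small $\eta>0$. Choose finitely many step functions $g$
such that each remaining $\mu$ satisfies $\|\mu-\Gamma g\|_\HH\le\eta$
for one of them. Let $\delta$ be small enough for Lemma
\ref{Lem:low}(ii) to apply to each pair $(\Gamma g,g)$. With
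$\widetilde m=\sqrt T\,\Gamma g$, inequality (\ref{Eq:CM}) gives
\[
\P_m\{Z\in A\}\le e^{\eta T/2}\,\P_{\widetilde m}\{Z\in A\}^{1-\eta}.
\]
The density of $\P_{\widetilde m}$ with respect to $\P_0$ is at most
$\exp(\sqrt T\phi(g))$. So, by Lemma \ref{Lem:low}(ii),
\[
\P_{\widetilde m}\{Z\in A\}\le e^{\eta T}\,\P_0\{Z\in A\}+e^{-KT}.
\]
Finally, apply (\ref{Eq:CM}) to the pair $(0,m_R)$, and average over an
event $\{\|m_R\|_\HH\le c\}$ of positive probability. By Jensen's
inequality,
\[
\P_0\{Z\in A\}\le c\,\P\{Z\in A\}^{1-\eta}.
\]
Together these give
$\P_m\{Z\in A\}\le c\,e^{2\eta T}\pi^{1-2\eta}\le c\,e^{(2+2K)\eta T}\pi$.
This proves (\ref{Eq:point}) if $(2+2K)\eta<\tau/2$.

Apply (\ref{Eq:point}) to $A=\{G_j>y\}\cap D(\delta,T)$ and integrate
over $y\in[0,1]$. Given $m_R$, the paths $Z^{B_j}$ are independent, so
we may multiply the resulting bounds. Taking expectations and using
(\ref{Eq:expm}) with $U=\bigcup_jB_j$, we obtain (\ref{Eq:dec}) for
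large $T$.
\end{proof}

\section{Small balls and Chung's law of the iterated logarithm}

Put $M(t,r)=\max_{0\le s\le r}|Z(t+s)-Z(t)|$. This section contains the
proofs of the next two theorems.

\begin{theorem}\label{Th:SB}
There is a constant $\kappa=\kappa(q,H)\in(0,\infty)$ such that
\[
\lim_{\ep\to0}\ep^{1/H}\log\P\{M(0,1)\le\ep\}=-\kappa.
\]
\end{theorem}

\begin{theorem}\label{Th:Chung}
For every $t\ge0$,
\begin{equation}\label{Eq:Chung}
\liminf_{r\to0}\frac{M(t,r)}{(r/\log\log(1/r))^H}
=\liminf_{r\to\infty}\frac{M(t,r)}{(r/\log\log r)^H}=\kappa^H
\qquad\hbox{a.s.}
\end{equation}
Moreover,
\begin{equation}\label{Eq:UChung}
\lim_{r\to0}\ \inf_{0\le t\le1}\frac{M(t,r)}{(r/\log(1/r))^H}=\kappa^H
\qquad\hbox{a.s.}
\end{equation}
\end{theorem}

We begin by finding the order of the small ball probability. The event
$\{M(0,1)\le\ep\}$ is not convex in the noise, so we obtain the lower
bound by steering the path.

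\begin{lemma}\label{Lem:order}
There are positive constants $c_{4,1}$ and $c_{4,2}$ such that, for all
small $\ep$,
\[
\exp\big(-c_{4,1}\ep^{-1/H}\big)\le\P\{\omega([0,1])\le\ep\}
\le\exp\big(-c_{4,2}\ep^{-1/H}\big).
\]
\end{lemma}

\begin{proof}
Corollary \ref{Cor:density}, applied to $n$ equal intervals, bounds the
probability by $(2c_{2,3}\,\ep n^H)^n$. The upper bound follows on
taking $n=\lfloor(2e\,c_{2,3}\,\ep)^{-1/H}\rfloor$.

For the lower bound it suffices, by scaling, to find an integer $\ell$
and a constant $A$ such that
\begin{equation}\label{Eq:steer}
\P\{M(0,n\ell)\le2A\}\ge e^{-cn}\qquad\hbox{for all }n\ge1.
\end{equation}
Take $R=1$ in Section 3, and let $x_0$ be a real zero of ${\bf H}_q$.
We first work under $\P_m$, where $m$ satisfies
\begin{equation}\label{Eq:tube}
|m-x_0|\le1\quad\hbox{and}\quad|{\bf H}_q(m)|\le1/\ell
\qquad\hbox{on }[0,n\ell].
\end{equation}
All estimates will be uniform in such $m$. For $0\le j<n$, let
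$I_j=[j\ell,(j+1)\ell]$ and $I_j'=[j\ell+1,(j+1)\ell-1]$.

By (\ref{Eq:Pm}), the mean of $Z(I_j')$ lies in $[-1,1]$. Its variance
is at least that of its component in the $q$-th chaos, and so at least
$c\ell$. A centered variable $F$ in the first $q$ chaoses satisfies
$\E F^+=\E F^-=\frac12\E|F|\ge c\|F\|_2$, by hypercontractivity. The
Paley-Zygmund inequality therefore gives $p>0$, depending only on $q$,
such that for large $\ell$ and both signs,
\begin{equation}\label{Eq:signs}
\P_m\{\pm Z(I_j')>\ell^{1/4}\}\ge p.
\end{equation}
Under $\P_m$, the second moment of $Z(I)$ is at most $c|I|^{2H}$ when
$|I|\le1$. So we can fix first $\ell$ and then $A$ such that the events
\[
E_j=\{|Z(I_j)-Z(I_j')|>\ell^{1/4}\}\cup\{\omega(I_j)>A\}
\]
have probability at most $p/16$.

Let $\mathcal S$ be generated by $W$ on the strips
$[j\ell-\frac12,j\ell+\frac12]\times(0,1)$, $0\le j\le n$. Each
$Z(I_j')$ is independent of $\mathcal S$. Given $\mathcal S$, the
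increment processes on the $I_j$ are independent. Call $j$ bad if
$\P_m(E_j|\mathcal S)>p/2$. This has probability at most $1/8$, and
depends only on the strips $j$ and $j+1$.

We use the following form of the Lov\'asz local lemma [Alon and Spencer
(2008), Lemma 5.1.1]. If each of $n$ events has probability at most
$x(1-x)^2$ and is independent of the family of all but two of the
others, then none of them occurs with probability at least $(1-x)^n$.
With $x=1/2$, no index is bad with probability at least $2^{-n}$.

If $j$ is not bad, (\ref{Eq:signs}) gives, for both signs,
\[
\P_m\big\{\pm Z(I_j)>0,\ \omega(I_j)\le A\,\big|\,\mathcal S\big\}\ge p/2.
\]
At each step choose the sign opposite to that of $Z(j\ell)$. Then
$|Z(j\ell)|\le A$ for all $j$, and $M(0,n\ell)\le2A$. Hence
$\P_m\{M(0,n\ell)\le2A\}\ge(p/4)^n$.

It remains to show that $m_1$ satisfies (\ref{Eq:tube}) with
probability at least $e^{-cn}$. Put $S=n\ell$, and choose $b>0$ such
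that $|m-x_0|\le2b$ implies (\ref{Eq:tube}). By the Gaussian
correlation inequality [Royen (2014)],
\[
\P\Big\{\max_{[0,S]}|m_1|\le b\Big\}
\ge\P\Big\{\max_{[0,1]}|m_1|\le b\Big\}^S\ge e^{-cS}.
\]
For a small constant $a>0$, the function
$\psi(s)=x_0\sin(as/S)/(as/S)$ is within $b$ of $x_0$ on $[0,S]$. Its
Fourier transform is supported in $[-a,a]$, where the spectral density
of $m_1$ is bounded below. So its squared Cameron-Martin norm is at
most $c\int\psi^2\le cS$. Translating a symmetric set by $\psi$
therefore lowers its probability by a factor of at most $e^{cS}$. This
proves (\ref{Eq:steer}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:SB}]
Put $T=\ep^{-1/H}$ and
\[
Q(T)=-\log\P\{\omega([0,T])\le1\}=-\log\P\{\omega([0,1])\le\ep\}.
\]
Apply Proposition \ref{Prop:dec} with $K=c_{4,1}$ to the intervals
\begin{equation}\label{Eq:blocks}
B_j=[(j-1)(1+R),\ (j-1)(1+R)+1].
\end{equation}
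For small $\ep$, every path with oscillation at most $2\ep$ lies in
$D(\delta,T)$. Hence, for large $T$ and all $n$,
\[
Q\big(n(1+R)T\big)\ge n\big(Q(T)-\tau T-\log2\big).
\]
Since $Q$ is nondecreasing, it follows that
\[
(1+R)\liminf_{S\to\infty}\frac{Q(S)}S\ge\limsup_{T\to\infty}\frac{Q(T)}T-\tau.
\]
As $R$ and $\tau$ are arbitrary, $Q(T)/T$ has a limit $\kappa_0$. By
Lemma \ref{Lem:order}, $0<\kappa_0<\infty$. Put
$\kappa=2^{-1/H}\kappa_0$. Since $\omega([0,1])\le2M(0,1)$, the upper
limit in the theorem is at most $-\kappa$.

For the converse, fix $n$ and take $R=1/n$, so that $B_1,\dots,B_n$ lie
in $[0,n+1]$. The event $E=\{\omega([0,n+1])\le2\ep\}$ has probability
$\exp(-(n+1+o(1))\kappa T)$. Proposition \ref{Prop:dec} gives
\[
\P\big(E\cap\{\omega([0,1])\le\ep\}\big)
\le\exp\big(-(2^{1/H}+n-1+o(1))\kappa T\big),
\]
which is $o(\P(E))$ because $2^{1/H}>2$. On
$E\cap\{\omega([0,1])>\ep\}$, the path visits the midpoint of its range
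over $[0,n+1]$ at some time $s\le1$.

Round $s$ to a point $s'$ of a grid in $[0,1]$ of mesh $\ep^{4+2q}$. By
(\ref{Eq:Xi}), $|Z(s)-Z(s')|\le\ep^2$ outside an event of probability
$c\exp(-\ep^{-2}/c)$, which is $o(\P(E))$ because $1/H<2$. We then have
$M(s',n)\le\ep+\ep^2$. A union bound over the grid gives
\[
\P\{M(0,n)\le\ep+\ep^2\}\ge c\,\ep^{4+2q}\,\P(E).
\]
By scaling, the lower limit in the theorem is at least
$-(1+1/n)\kappa$. Now let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Chung}]
By Theorem \ref{Th:SB}, for each $\lambda>0$,
\begin{equation}\label{Eq:SBy}
\P\{M(t,r)\le(\lambda r/y)^H\}=\exp\big(-(\kappa/\lambda+o(1))y\big)
\qquad\hbox{as }y\to\infty.
\end{equation}

We start with the lower bounds. Let $\lambda<\kappa$ and $r_n=\rho^n$,
where $0<\rho<1$. With $r=r_n$ and $y=\log n$, the probabilities in
(\ref{Eq:SBy}) are summable. The Borel-Cantelli lemma and monotonicity
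in $r$ give the lower bound in (\ref{Eq:Chung}) at zero, on letting
$\rho\uparrow1$ and $\lambda\uparrow\kappa$. At infinity we use
$r_n=\rho^{-n}$.

For (\ref{Eq:UChung}), choose $\tau>0$ with $(1+\tau)\lambda<\kappa$.
Take $y=\log(1/r_n)$, and let $t$ run over a grid of mesh
$r_n^{1+\tau}$. The probabilities are summable over $n$ and the grid.
Since $Z$ is H\"older continuous of every order less than $H$, moving
$t$ to the grid changes $M(t,r_n)$ by $o((r_n/y)^H)$. We conclude as
before.

For the upper bounds, let $\kappa<\lambda<\lambda'$. Put
$r_n=(n!)^{-2}$, so that $\log\log(1/r_n)\sim\log n$. The bands
$(r_n/(n+1),\,nr_n)$ are disjoint. Let $M_n$ be the analogue of
$M(t,r_n)$ for the process $Z_{a,b}$ of the $n$-th band. The $M_n$ are
independent, and Lemma \ref{Lem:band} gives
\[
\sum_n\P\{|M_n-M(t,r_n)|>n^{-\nu/2}r_n^H\}<\infty.
\]
With (\ref{Eq:SBy}), this shows that
$\sum_n\P\{M_n\le(\lambda'r_n/\log n)^H\}=\infty$. The two
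Borel-Cantelli lemmas give the upper bound in (\ref{Eq:Chung}) at zero.
At infinity we use $r_n=(n!)^2$ and the bands $(r_n/n,\,(n+1)r_n)$.

For (\ref{Eq:UChung}), let $0<\tau<1-\kappa/\lambda$, $N=r^{-\tau}$ and
$y=\log(1/r)$. Consider the points $t_j=2jNr$ of $[0,1]$. The increment
processes of $Z_{r/N,Nr}$ on the intervals $[t_j,t_j+r]$ are
independent. By Lemma \ref{Lem:band}, outside an event of probability
$O(r)$ they are all within $N^{-\nu/2}r^H$ of those of $Z$. By
(\ref{Eq:SBy}), we get
\[
\P\Big\{\min_jM(t_j,r)>(\lambda'r/y)^H\Big\}
\le\exp\big(-r^{\tau-1+\kappa/\lambda+o(1)}\big)+O(r).
\]
This is summable along $r=\rho^n$, and monotonicity in $r$ completes
the proof.
\end{proof}

\section{Local times of Hermite processes}

The local time $L(x,U)$ is the density, with respect to $dx$, of the
occupation measure of $Z$ over the time set $U$. We write
$L(x,t)=L(x,[0,t])$ and $L^*(U)=\sup_xL(x,U)$.

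\subsection{Joint continuity and tail probabilities}

\begin{theorem}\label{Th:tail}
The process $Z$ has a local time $L(x,t)$ that is jointly continuous
almost surely. There is a constant $\theta=\theta(q,H)\in(0,\infty)$
such that
\[
\lim_{y\to\infty}\frac{\log\P\{L(0,1)>y\}}{y^{1/H}}
=\lim_{y\to\infty}\frac{\log\P\{L^*([0,1])>y\}}{y^{1/H}}=-\theta.
\]
\end{theorem}

The continuity comes from Berman's method [see Geman and Horowitz
(1980)], which Proposition \ref{Prop:SLND} makes available. Fix
$0<\gamma<(1-H)/(2H)$.

\begin{lemma}\label{Lem:mom}
A jointly continuous local time exists. For every finite union $U$ of
bounded intervals, all $x,y\in\R$ and all $n\ge1$,
\begin{equation}\label{Eq:mom}
\begin{split}
\|L(x,U)\|_n&\le c\,n^H|U|^{1-H},\\
\|L(x,U)-L(y,U)\|_n&\le c\,n^{H(1+\gamma)}|U|^{1-H(1+\gamma)}|x-y|^\gamma.
\end{split}
\end{equation}
Moreover, $\P\{L^*([0,1])>y\}\le c\exp(-y^{1/H}/c)$ for $y>0$.
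\end{lemma}

\begin{proof}
We first replace $L$ by the convolution of the occupation measure with
a Gaussian kernel. Let $n$ be even, $t_0=0$ and $v_{n+1}=0$. By Fourier
inversion and Proposition \ref{Prop:SLND}, the $n$-th moment of
$L(x,U)-L(y,U)$ is at most
\[
c^nn!\,|x-y|^{n\gamma}\int_{\substack{t_1<\dots<t_n\\ t_j\in U}}\int_{\R^n}
\prod_{j=1}^n|v_j-v_{j+1}|^\gamma\,
e^{-c_{2,1}|v_j|^{1/H}(t_j-t_{j-1})}\,dv\,dt.
\]
The product $\prod_j|v_j-v_{j+1}|^\gamma$ is bounded by a sum of at
most $2^n$ terms $\prod_j|v_j|^{\gamma e_j}$, where $e_j\in\{0,1,2\}$
and $\sum_je_j=n$. For each term, the integral in $v$ is at most
$c^n\prod_j(t_j-t_{j-1})^{-b_j}$, where
$b_j=H(1+\gamma e_j)\le H(1+2\gamma)<1$. The map
$t\mapsto|U\cap[0,t]|$ preserves measure on $U$ and does not increase
distances. So the integral in $t$ is at most the Dirichlet integral
\[
\frac{\prod_j\Gamma(1-b_j)}{\Gamma(1+n-nH(1+\gamma))}\,
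|U|^{n-nH(1+\gamma)},
\]
where $\Gamma$ now denotes Euler's function. Stirling's formula gives
the second bound in (\ref{Eq:mom}). The first is obtained in the same
way with $\gamma=0$.

By dominated convergence in these integrals, the smoothed local times
converge in $L^n(\P)$ as the kernel shrinks. The limit satisfies
(\ref{Eq:mom}). By Kolmogorov's criterion it has a jointly continuous
version, and this version is an occupation density.

If $J$ is an interval of levels and $n\ge2/\gamma$, dyadic chaining
gives
\begin{equation}\label{Eq:chain}
\Big\|\max_{x,y\in J}|L(x,1)-L(y,1)|\Big\|_n
\le c\,n^{H(1+\gamma)}|J|^\gamma\sum_{k\ge0}2^{k/n-k\gamma}
\le c\,n^{H(1+\gamma)}|J|^\gamma.
\end{equation}
So if $|J|=n^{-H}$, then $\max_JL(\cdot,1)$ exceeds a suitable constant
times $n^H$ with probability at most $e^{-n}$. We cover $[-n^q,n^q]$ by
such intervals. By (\ref{Eq:Xi}), $Z$ leaves this set before time 1
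with probability at most $c\,e^{-n^2/c}$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:tail}]
Put
\[
\Lambda(T)=\log\E e^{L(0,T)},\qquad
\Lambda^*(T)=\log\E e^{L^*([0,T])}.
\]
By scaling, these are the logarithmic moment generating functions of
$L(0,1)$ and $L^*([0,1])$ at $T^{1-H}$. Lemma \ref{Lem:mom} gives
$\Lambda^*(T)\le cT$ for $T\ge1$, and also
\begin{equation}\label{Eq:expU}
\E e^{\lambda L(0,U)}\le c\exp\big(c\,\lambda^{1/(1-H)}|U|\big)
\qquad\hbox{for }\lambda>0.
\end{equation}
Since $L^*([0,1])\ge1/\omega([0,1])$, Lemma \ref{Lem:order} shows that
\[
\Lambda_0:=\liminf_{T\to\infty}\frac{\Lambda^*(T)}T
\ge\sup_{a>0}\big(a-c_{4,1}a^{1/H}\big)>0.
\]
We will prove that $\Lambda(T)/T$ and $\Lambda^*(T)/T$ both tend to
$\Lambda_0$. Kasahara's Tauberian theorem [Bingham et al.\ (1987),
Theorem 4.12.7] then gives both limits in the theorem, with
$\theta=\sup_{\lambda>0}(\lambda-\Lambda_0\lambda^{1/(1-H)})$.

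\medskip
{\it Step 1: $\Lambda(T)\le\Lambda^*(T)\le\Lambda(T)+o(T)$.} Let $x$
maximize $L(\cdot,1)$. Round the first hitting time of $x$ down to a
point $s$ of a grid of mesh $T^{-A}$. Then
$L^*([0,1])\le L(x,[s,s+1])$. By (\ref{Eq:Xi}),
$|x-Z(s)|\le T^{2q-A/2}$ outside an event of probability
$c\exp(-T^4/c)$. Apply (\ref{Eq:chain}), with $n=\lceil T^3\rceil$, to
$Z(s+\cdot)-Z(s)$ for every grid point $s$. If $A$ is a large constant
and $T$ is large, then outside an event of probability $e^{-T^2}$,
\[
L^*([0,1])\le1+\max_sL(Z(s),[s,s+1]).
\]
Each term in the maximum has the law of $L(0,1)$. Using the
Cauchy-Schwarz inequality on the exceptional event, we get
\[
e^{\Lambda^*(T)}\le2T^A\exp\big(T^{1-H}+\Lambda(T)\big)+e^{cT-T^2/2},
\]
which is what we need.

\medskip
{\it Step 2: $\limsup_{S\to\infty}\Lambda(S)/S\le\Lambda_0$.} By
(\ref{Eq:expU}), there is a constant $K_0$ such that the event
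$\{L(0,S)>K_0S\}$ contributes at most 1 to $\E e^{L(0,S)}$ for
$S\ge1$. Fix $p>1$ and a small $\eta>0$. Let $\delta$ and $T_0$ be
given by Proposition \ref{Prop:dec} for $R=\tau=\eta$ and
$K=pK_0/\eta$. Choose $k\ge1/(\delta\eta)$ and scales
$T_1<\dots<T_k$, all larger than $T_0$ and $1/\eta$, such that
$T_i/\eta<\delta T_{i+1}$ and
\begin{equation}\label{Eq:Ti}
\log\E e^{pL^*([0,T_i])}=\Lambda^*\big(p^{1/(1-H)}T_i\big)
\le\big(p^{1/(1-H)}\Lambda_0+\eta\big)T_i.
\end{equation}

Let $S$ be large, and suppose that $L(0,S)\le K_0S$. Call the
components of $\{t\in[0,S]:Z(t)\ne0\}$ excursions. The ranges
$[\delta T_i,T_i/\eta]$ are disjoint. So for at least one $T=T_i$, the
excursions with length in $[\delta T,T/\eta]$ have total length at most
$S/k\le\delta\eta S$. For this $T$, at most $2\eta S/T$ excursions have
length $\delta T$ or more.

Consider the blocks $TB_j$ that lie in $[0,S]$, with $B_j$ as in
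(\ref{Eq:blocks}). Call a block flat if the increment process of
$T^{-H}Z(T\,\cdot)$ on $B_j$ belongs to $D(\delta,T)$. A block that is
not flat has a subinterval of length $\delta T$ without zeros. If it
also carries local time at 0, it contains an endpoint of an excursion
of length at least $\delta T$. So there are at most $4\eta S/T$ such
blocks. In addition, at most $\eta S/T$ blocks carry local time more
than $K_0T/\eta$ at 0.

Let $U$ be the union of these two kinds of blocks with the part of
$[0,S]$ that is covered by no block. Then $|U|\le7\eta S$, and
\begin{equation}\label{Eq:split}
L(0,S)\le\sum_jF_j+L(0,U),\qquad
F_j=\min\Big\{L^*(TB_j),\frac{K_0T}\eta\Big\}\,\I_{\{TB_j\ {\rm flat}\}}.
\end{equation}

Now fix $T=T_i$. We have $pF_j\le KT$. Expand the product
$\prod_j(1+(e^{pF_j}-1))$, and apply Proposition \ref{Prop:dec} to each
term, with $G_j=e^{-KT}(e^{pF_j}-1)$. This yields
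\[
\E e^{p\sum_jF_j}\le\big(3e^{\eta T}\,\E e^{pL^*([0,T])}\big)^{S/T}.
\]
There are $k$ possible values of $T$, and for each at most
$2^{S/T}\le2^{\eta S}$ possible sets $U$. We sum over all these
choices. For each of them we apply H\"older's inequality to the
exponential of (\ref{Eq:split}), and use (\ref{Eq:Ti}) and
(\ref{Eq:expU}). The result is
\[
\limsup_{S\to\infty}\frac{\Lambda(S)}S\le p^{H/(1-H)}\Lambda_0+c_p\,\eta,
\]
where $c_p$ does not depend on $\eta$. Let $\eta\to0$ and then
$p\to1$. Together with Step 1, this proves the theorem.
\end{proof}

\subsection{Exact H\"older conditions}

Put $\varphi_1(r)=r^{1-H}(\log\log1/r)^H$ and
$\varphi_2(r)=r^{1-H}(\log1/r)^H$.

\begin{theorem}\label{Th:Holder}
Let $\theta$ be the constant in Theorem \ref{Th:tail}.
\begin{itemize}
\item[(i)] For every $t\ge0$, almost surely,
\[
\limsup_{r\to0}\frac{L^*([t,t+r])}{\varphi_1(r)}
=\limsup_{r\to\infty}\frac{L^*([t,t+r])}{r^{1-H}(\log\log r)^H}
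=\theta^{-H}.
\]
\item[(ii)] Almost surely,
\[
\lim_{r\to0}\ \sup_{0\le t\le1}\frac{L^*([t,t+r])}{\varphi_2(r)}=\theta^{-H}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Put $V(t,r)=r^{H-1}L(Z(t),[t,t+r])$, which has the law of $L(0,1)$. By
Theorem \ref{Th:tail}, each of $V(t,r)$ and $r^{H-1}L^*([t,t+r])$
exceeds $(\lambda y)^H$ with probability
$\exp(-(\theta\lambda+o(1))y)$.

For the upper bounds, take $\lambda>1/\theta$ and apply the
Borel-Cantelli lemma along geometric sequences with ratio close to 1.
In (ii), we also use that every interval $[t,t+r]$ with $t\le1$ is
contained in one of $O(1/(\tau r))$ fixed intervals of length
$(1+\tau)r$, where $\tau>0$ is arbitrary.

For the lower bounds, we approximate $V(t,r)$ by a function of one
band. Let $a,b,N$ be as in Lemma \ref{Lem:band}. Let $\chi$ be a
Lipschitz probability density on $[-1,1]$, and $d=N^{-\nu/3}$. Define
\[
\widetilde V(t,r)=\int_0^1\frac1d\,
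\chi\Big(\frac{Z_{a,b}([t,t+rs])}{d\,r^H}\Big)\,ds.
\]
By (\ref{Eq:mom}) and Lemma \ref{Lem:band},
$\|\widetilde V-V\|_p\le c_p(d^\gamma+d^{-2}N^{-\nu})$. Hence
$\P\{|\widetilde V-V|>1\}$ decreases faster than every power of $N$.

Let $\lambda<1/\theta$. For (i), use the sequences $r_n=(n!)^{\mp2}$
and the disjoint bands from the proof of Theorem \ref{Th:Chung}. The
events $\{\widetilde V(t,r_n)>(\lambda\log n)^H\}$ are independent, and
their probabilities have an infinite sum. The probabilities that
$|\widetilde V-V|>1$ are summable.

For (ii), take $0<\tau<1-\theta\lambda$, $N=r^{-\tau}$, the band
$(r/N,Nr)$ and the points $t_j=2jNr$. The variables
$\widetilde V(t_j,r)$ are independent, so
\[
\P\Big\{\max_jV(t_j,r)\le(\lambda\log1/r)^H\Big\}
\le\exp\big(-r^{\tau-1+\theta\lambda+o(1)}\big)+O(r).
\]
The Borel-Cantelli lemmas and monotonicity in $r$ finish both cases.
\end{proof}

\subsection{Hausdorff measure of the graph and the level sets}

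Let $\mathcal M^\varphi$ be the Hausdorff measure with measure function
$\varphi$, and put $\varphi_3(r)=r^{2-H}(\log\log1/r)^H$. The covering
argument below is that of Talagrand (1995) and Xiao (1997).

\begin{theorem}\label{Th:Hausdorff}
Almost surely,
$0<\mathcal M^{\varphi_3}\{(t,Z(t)):0\le t\le1\}<\infty$. There is a
constant $c_{5,1}>0$ such that, for every $x\in\R$, almost surely
\[
c_{5,1}\,L(x,1)\le\mathcal M^{\varphi_1}\{t\in[0,1]:Z(t)=x\}<\infty.
\]
\end{theorem}

\begin{proof}
We begin with the lower bounds. The image of Lebesgue measure on the
graph gives mass at most $2rL^*([t-r,t+r])$ to the disc of radius $r$
around $(t,Z(t))$. For fixed $t>0$, Theorem \ref{Th:tail} and the
Borel-Cantelli lemma show that this is at most $c\,\varphi_3(r)$ for
all small $r$, almost surely. Fubini's theorem and the density theorem
of Rogers and Taylor (1961) give the lower bound for the graph.

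Next let $I\subset[a,1]$, where $a>0$. In the proof of Lemma
\ref{Lem:mom} we may then bound $t_1^{-H}$ by $a^{-H}$, which gives
\[
\E L(x,I)^{n+1}\le c^{n+1}n^{nH}a^{-H}|I|^{1+n(1-H)}.
\]
Take $n=\lceil\log k\rceil$, and sum over the dyadic intervals of
length $2^{-k}$ in $[a,1]$. For a large constant $A$ that does not
depend on $a$,
\[
\E\sum_IL(x,I)\,\I_{\{L(x,I)>A\varphi_1(2^{-k})\}}\le c\,a^{-H}k^{-2}.
\]
So, for $L(x,dt)$-almost every $t$, all small dyadic intervals $I$ that
contain $t$ satisfy $L(x,I)\le A\varphi_1(|I|)$. The mass distribution
principle gives the lower bound for the level set.

For the upper bounds, call a dyadic interval $I$ of length $2^{-k}$
good if
\[
\omega(I)\le\big(10\,\kappa_0\,2^{-k}/\log k\big)^H,
\]
with $\kappa_0$ as in the proof of Theorem \ref{Th:SB}. With 5 in place
of 10, this event has probability $k^{-1/5+o(1)}$. Fix a dyadic
interval of length $2^{-2n}$, and consider its ancestors of length
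$2^{-k}$ for $k=n+2j\lfloor\sqrt n\rfloor\le2n$. With
$N=2^{\lfloor\sqrt n\rfloor}$, the bands $(2^{-k}/N,\,2^{-k}N)$ are
disjoint. By Lemma \ref{Lem:band} and independence, the probability
that none of these ancestors is good is at most $\exp(-n^{1/4}/c)$ for
large $n$.

Let $\mathcal C_n$ consist of the maximal good dyadic intervals in
$[0,1]$ with length between $2^{-2n}$ and $2^{-n}$, together with the
dyadic intervals of length $2^{-2n}$ that these do not cover. A good
interval satisfies $\varphi_1(|I|)\,\omega(I)\le c|I|$. For the other
intervals we use the Cauchy-Schwarz inequality, the bound
$\|\omega(I)\|_2\le c|I|^H$ and the probability estimate just obtained.
Thus, for every dyadic interval $J$ and all large $n$,
\begin{equation}\label{Eq:cover}
\E\sum_{I\in\mathcal C_n,\,I\subset J}\varphi_1(|I|)\,\omega(I)\le c|J|.
\end{equation}

The graph over $I$ is covered by $1+\omega(I)/|I|$ squares of side
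$|I|$. So (\ref{Eq:cover}) and Fatou's lemma show that the graph has
finite $\mathcal M^{\varphi_3}$-measure.

Finally, let $J=[a,2a]$ with $a=2^{-l}$, and condition on the
increments of $Z$ after time $a$. These determine the intervals of
$\mathcal C_n$ in $J$ and their oscillations. By Corollary
\ref{Cor:density}, the conditional density of $Z(a)$ is at most
$c\,a^{-H}$. So $Z$ takes the value $x$ on $I\subset J$ with
conditional probability at most $c\,a^{-H}\omega(I)$. By
(\ref{Eq:cover}) and Fatou's lemma,
\[
\E\,\mathcal M^{\varphi_1}\{t\in J:Z(t)=x\}\le c\,a^{1-H}.
\]
Summing over $l\ge1$ completes the proof.
\end{proof}

\begin{remark}
We have proved that $\kappa$ and $\theta$ exist, but we have not
computed them. The inequality $L^*([0,1])\,\omega([0,1])\ge1$ shows
that $\theta\le2^{1/H}\kappa$.
\end{remark}

\end{document}
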